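\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\n}{\nabla}
\newcommand{\del}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
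\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[A Sharp Condition for CRT]{Constant Rank Theorems for Curvature Problems: a necessary and sufficient condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the smooth fully nonlinear elliptic operators on a space form that obey the constant rank theorem away from the zeros of the tensor. The condition, which we call null convexity, involves only singular non-negative forms and only the directions in their kernels. It is sufficient for Codazzi tensors on every Riemannian manifold, even if they are merely bounded and measurable: a solution that never reaches the zero form is either locally uniformly positive definite, or smooth and of constant rank. This gives a constant rank theorem for convex viscosity solutions of uniformly elliptic equations. We also find all exponents and data for which the $L_p$-Christoffel--Minkowski equation has the local constant rank property.
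\end{abstract}

\maketitle

\section{Introduction}

We determine the elliptic equations for which the rank of a non-negative solution cannot jump. The known general hypotheses for such a constant rank theorem (CRT) are variants of the convexity of $A\mapsto F(A^{-1})$. They are sufficient conditions, and they are applied to classical solutions. We have two goals. The first is to replace them, and in particular the hypothesis of Bryan, Ivaki and Scheuer \cite[Thm.~1.6]{BIS}, by a condition that is also necessary. The second is to prove the CRT for bounded solutions, with no a priori smoothness. The Christoffel--Minkowski equation shows the idea.

\begin{thm}\label{model}
Let $1\leq k\leq n-1$ and let $\phi>0$ be smooth on an open set $\Omega\subset\bbS^n$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\n^2\phi^{-1/k}+\phi^{-1/k}g\geq0$ in $\Omega$.
\item If $s$ is smooth on a connected open subset of $\Omega$, $r:=\n^2s+sg\geq0$ and $\si_k(r)=\phi$, then $r$ has constant rank.
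\end{enumerate}
\end{thm}

The implication from (i) to (ii) is due to Guan and Ma \cite{GM}. The equivalence is a case of Corollary \ref{homogeneous}, and the reason for it is the following. Put $\Psi=\si_k^{1/k}$ and $f=\phi^{1/k}$. At a point where $\ker r$ is spanned by a unit vector $v$, the least eigenvalue satisfies
\[
\Psi^{ij}\la_{1;ij}=-q\big(\n_vr-f^{-1}f_{;v}\,r\big)-f^2\big((f^{-1})_{;vv}+f^{-1}\big),
\]
where $q$ is a non-negative quadratic form. Under (i) the right hand side is non-positive, as the maximum principle requires. If (i) fails, we can choose the third derivatives of $s$ to make it positive. The identity turns out to be the only constraint on $\n^2\la_1$, so some solution has an isolated zero of $\la_1$.

The general statement needs two definitions. Let $(M^n,g,\n)$ be a Riemannian manifold with $n\geq2$. We identify symmetric forms with self-adjoint endomorphisms and write $\la_1\leq\dots\leq\la_n$ for the eigenvalues. A symmetric $2$-tensor $\al$ is Codazzi if $\n\al$ is totally symmetric.

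\begin{defn}\label{def:operator}
An \emph{elliptic operator} is a smooth function $F=F(A,x)$ on an open subset $\cU$ of the bundle of symmetric forms, such that each fibre $\cU_x$ is a convex cone containing the positive definite forms, and $(F^{ij}):=(\del F/\del A_{ij})>0$ whenever $A\geq 0$.

A \emph{solution} is a measurable symmetric $2$-tensor $\al\geq0$ which locally takes values in a compact subset of $\cU$, is Codazzi in the sense of distributions, and satisfies $F(\al,x)=0$ almost everywhere. A point is \emph{degenerate} if $\essinf\la_1(\al)=0$ on each of its neighborhoods.
\end{defn}

We do not require $F$ to be a function of the eigenvalues. Let $A\in\cU_x$, let $\eta$ be a symmetric form at $x$ and let $v\in T_xM$. Let $\tau_t$ be parallel transport along $\ga(t)=\exp_x(tv)$. We write $\dot F(A,\eta,v)$ and $\ddot F(A,\eta,v)$ for the first two derivatives at $t=0$ of
\begin{equation}\label{curve}
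t\mapsto F\big(\tau_t(A+t\eta),\ga(t)\big).
\end{equation}
Let $A^+$ be the inverse of $A$ on its range, extended by zero on $\ker A$. Our convention for the curvature is $R(X,Y)=\n^2_{X,Y}-\n^2_{Y,X}$, so that $R_v:=R(\cdot,v)v$ is non-negative on the sphere.

\begin{defn}\label{def:null}
We call $(A,\eta,v)$ a \emph{null triple} if $A\geq0$ is singular and $v\in\ker A\subset\ker\eta$. For a null triple we put
\[
Q(A,\eta,v)=\ddot F(A,\eta,v)+F^{ij}\big(2\eta A^+\eta+AR_v\big)_{ij}.
\]
The operator $F$ is \emph{null convex} if $Q\geq0$ for all null triples with
\[
A\neq0,\qquad F(A,x)=0,\qquad \dot F(A,\eta,v)=0.
\]
\end{defn}

\begin{thm}[CRT for bounded solutions]\label{CRT}
Let $F$ be a null convex elliptic operator on $(M,g)$ and let $\al$ be a solution. Then $\al$ is smooth near every degenerate point $x_0$, and its rank is constant near $x_0$ unless $\al(x_0)=0$.

In particular, let $M$ be connected and let $F(0,x)\neq0$ whenever $0\in\cU_x$. Then either $\al$ is locally uniformly positive definite, or $\al$ is smooth and of constant rank less than $n$.
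\end{thm}

If $M$ has constant curvature $K$, then
\[
r[u]:=\n^2u+Kug
\]
is Codazzi for every function $u$, and we can allow the general equation
\begin{equation}\label{jet}
F(r[u],du,u,x)=0,\qquad r[u]\geq0.
\end{equation}
Here $F(A,p,z,x)$ is smooth on an open set whose non-empty fibres over $(p,z,x)$ are cones as above, and $(F^{ij})>0$ for $A\geq0$. A solution is a function $u\in C^{1,1}_{\rm loc}$ which satisfies \eqref{jet} almost everywhere and for which $(r[u],du,u,x)$ stays locally in a compact subset of the domain. Definition \ref{def:null} is unchanged, provided that in \eqref{curve} we move $(p,z)$ along $\ga$ by
\begin{equation}\label{transport}
z'=p(\ga'),\qquad \n_tp=-Kz\,g(\ga',\cdot).
\end{equation}

\begin{thm}[Characterization of the CRT]\label{iff}
Let $M$ have constant curvature and let $F$ be as in \eqref{jet}. The following are equivalent.
\begin{enumerate}[(i)]
\item $F$ is null convex.
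\item For every smooth solution $u$ on an open subset of $M$, the rank of $r[u]$ is locally constant on $\{r[u]\neq0\}$.
\item Every $C^{1,1}$ solution $u$ on an open subset of $M$ is smooth near each degenerate point $x_0$ of $r[u]$, and the rank of $r[u]$ is constant near $x_0$ unless $r[u](x_0)=0$.
\end{enumerate}
If (i) fails, there is a smooth solution on a small ball such that $r[u]$ has rank $n-1$ at the center and rank $n$ at all other points.
\end{thm}

\begin{rem}
In $\bbR^n$, null convexity says that for all $(p,z,x)$ and $v\neq0$ the set
\[
\big\{(B,t)\colon B>0\text{ on }v^\perp,\ F(B^{-1}\oplus0,\,p,\,z+t\,p\cdot v,\,x+tv)\leq0\big\}
\]
is locally convex. Indeed, with $A=B^{-1}\oplus0$, the Hessian of the defining function in the direction $(-B\eta B,c)$ is $Q(A,\eta,cv)$, and one-dimensional kernels suffice by Lemma \ref{corank}. Thus only the values of $F$ at singular forms matter, and only one direction in the variables $(z,x)$.
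\end{rem}

\begin{rem}
The hypothesis of \cite[Thm.~1.6]{BIS} is an inequality along a given smooth solution. Theorem \ref{along} is our result of that type. It is necessary and sufficient on every manifold, also at the zeros of $\al$, and it contains the theorem of \cite{BIS}.

Null convexity by itself does not control the zeros of $\al$. Remark \ref{examples} shows this, and also that neither the boundedness of $\al$ nor the smoothness of $F$ can be dropped. We do not claim a converse of Theorem \ref{CRT} on general manifolds, where curvature obstructs the existence of Codazzi tensors \cite{DS}.
\end{rem}

The CRT goes back to Caffarelli and Friedman \cite{CF} and to Korevaar and Lewis \cite{KL}. The convexity of $F(A^{-1})$ was introduced by Alvarez, Lasry and Lions \cite{ALL}. It was shown to imply the CRT by Caffarelli, Guan and Ma \cite{CGM} and by Bian and Guan \cite{BG09}, who later reduced it to the convexity of a sublevel set \cite{BG10}. Other proofs and extensions are in \cite{SW16,SW21,BIS,OY,LXZ1}. The closest result on sufficiency is \cite[Thm.~3.2]{BG09}. It already uses a quadratic form at singular matrices, but tests it in all directions of $(z,x)$ and also off the zero set of $F$. For smooth solutions in $\bbR^n$, our sufficiency proof is a refinement of that argument. The main new points are the converse and the passage to bounded solutions.

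Necessary and sufficient conditions for a \emph{parabolic} equation to preserve convexity were found in \cite{JT,LM}, and inverse concavity on the boundary of the positive cone occurs in this role in \cite{AMZ}. Liu, Xu and Zhou \cite{LXZ2} proved the sharpness of a minimum principle for $\si_k(D^2u)$ when $\Delta u=G(u)$. They correct a quartic polynomial to an exact solution, and Section \ref{sec:necessity} follows the same plan. For bounded solutions we use a version of Savin's small perturbation theorem \cite{Savin}, and the Legendre transform together with the Evans--Krylov theorem as in \cite{CY}. Savin's theorem was combined with the classical CRT on the regular set by Zhou and Zhu \cite{ZZ} for entire solutions of the $k$-Hessian equation.

Section \ref{sec:appl} contains the applications. We treat smooth solutions in Section \ref{sec:smooth} and construct the counterexamples in Section \ref{sec:necessity}. In Section \ref{sec:weak} we prove a Liouville theorem and complete the proofs of Theorems \ref{CRT} and \ref{iff}.

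\section{Applications}\label{sec:appl}

We say that an equation has the \emph{constant rank property} if all its smooth solutions on connected open sets have constant rank. This is a local property. Its failure does not exclude positive definite global solutions.

\begin{assum}\label{assum}
$\Ga\subset\bbR^n$ is an open, convex, symmetric cone containing the positive cone $\Ga_+$ and the point $(0,1,\dots,1)$. The function $\Psi\in C^\infty(\Ga)$ is positive, symmetric and one-homogeneous, with $\del_i\Psi>0$. For $\mu_i>0$ we put
\[
\Psi_*(\mu_1,\dots,\mu_{n-1})=\Psi(\mu_1^{-1},\dots,\mu_{n-1}^{-1},0)^{-1}.
\]
\end{assum}

\begin{cor}[Homogeneous equations]\label{homogeneous}
Let $\Psi$ satisfy Assumption \ref{assum} and let $0<f\in C^\infty(M)$. If $M$ has constant curvature $K$, then $\Psi(\al)=f$ has the constant rank property if and only if
\[
\Psi_*\text{ is concave}\qquad\text{and}\qquad \n^2f^{-1}+Kf^{-1}g\geq0.
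\]
On any manifold these conditions imply null convexity, if $K(x)$ denotes the least sectional curvature at $x$.
\end{cor}

\begin{proof}
Let $F=\Psi-f$. By Lemma \ref{corank} we may assume $\ker A=\bbR v$ and $|v|=1$. Put
\[
q_A(\eta)=\Psi^{ij,kl}\eta_{ij}\eta_{kl}+2\Psi^{ij}(\eta A^+\eta)_{ij},
\]
and let primes denote derivatives along $\ga$. The constraints $F=\dot F=0$ say that $\Psi(A)=f$ and $\eta=\eta_0+(f'/f)A$ with $\Psi^{ij}(\eta_0)_{ij}=0$. Homogeneity gives $\Psi^{ij,kl}A_{kl}=0$, and hence $q_A(\eta)=q_A(\eta_0)+2f'^2/f$. In constant curvature $\Psi^{ij}(AR_v)_{ij}=Kf$, so
\begin{equation}\label{Qhom}
Q=q_A(\eta_0)+f^2\big((f^{-1})''+Kf^{-1}\big).
\end{equation}
On a general manifold the same holds with $\geq$, because $(\Psi^{ij})$ commutes with $A$.

Since $\eta_0$ ranges over a vector space, \eqref{Qhom} is always non-negative if and only if both terms are. Let $B$ be the inverse of $A$ on $v^\perp$. Then
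\[
\frac{d^2}{dt^2}\Big|_{t=0}\Psi_*(B-tB\eta B)=-f^{-2}\big(q_A(\eta)-2f'^2/f\big)=-f^{-2}q_A(\eta_0).
\]
Every $B>0$ occurs up to scaling, so the first term has the right sign exactly when $\Psi_*$ is concave. Now apply Theorems \ref{CRT} and \ref{iff}.
\end{proof}

In \cite[Thm.~1.4]{CGM} and \cite[Thm.~1.2]{BIS}, inverse concavity is assumed on all of $\Ga_+$. Here it is needed only on a face, and for $n=2$ it is automatic. For $\Psi=\si_k^{1/k}$ on the G\aa rding cone $\Ga_k$, $k\leq n-1$, the function $\Psi_*=(\si_{n-1}/\si_{n-1-k})^{1/k}$ is concave. This proves Theorem \ref{model}.

\begin{cor}[$L_p$-Christoffel--Minkowski equation]
Let $1\leq k\leq n-1$, $p\in\bbR$ and $0<\phi\in C^\infty(\bbS^n)$. The equation
\[
\si_k(r[s])=s^{p-1}\phi,\qquad s>0,\quad r[s]\geq0,
\]
has the constant rank property if and only if either
\begin{enumerate}[(i)]
\item $p\geq1$ and $r[\phi^{-1/(p+k-1)}]\geq0$, or
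\item $p=1-k$ and $\phi$ is constant.
\end{enumerate}
\end{cor}

\begin{proof}
Formula \eqref{Qhom} holds with $f^{-1}=\psi z^b$, where $\psi=\phi^{-1/k}$, $b=(1-p)/k$, and $z''=-z$ by \eqref{transport}. The number $y=z'/z$ is arbitrary. So null convexity means that along all unit speed great circles
\[
\psi''+(1-b)\psi+2b\psi'y+b(b-1)\psi y^2\geq0\qquad\text{for all }y\in\bbR.
\]
If $b\leq0$, the minimum over $y$ equals $(1-b)\psi w^{-1}(w''+w)$, where $w=\psi^{1/(1-b)}=\phi^{-1/(p+k-1)}$. This gives (i). If $0<b<1$, the inequality fails for large $y$. If $b=1$, it holds exactly when $\psi'\equiv0$. If $b>1$, it fails for $y=0$ at a maximum of $\psi$.
\end{proof}

The sufficiency of (i) is due to Hu, Ma and Shen \cite{HMS}. Next we consider a non-homogeneous equation. For constant coefficients, \cite[Thm.~2.4]{BIS} requires $\n^2\phi\leq\phi g$, which implies the following condition.

\begin{cor}[A non-homogeneous curvature problem]
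Let $1\leq j\leq\ell\leq n-1$, let $c_j,\dots,c_\ell>0$ be constants and let $0<\phi\in C^\infty(\bbS^n)$ satisfy
\[
\n^2\phi^{-1/\ell}+\frac j\ell\,\phi^{-1/\ell}g\geq0.
\]
Then $F=\sum_{k=j}^\ell c_k\si_k-\phi$ is null convex on $\Ga_\ell$, and Theorem \ref{CRT} applies.
\end{cor}

\begin{proof}
Let $\ker A=\bbR v$, $|v|=1$, and write $\dot\si_k=\si_k^{ab}\eta_{ab}$. The inequality $q_A(\eta)\geq2(\Psi^{ab}\eta_{ab})^2/\Psi$ for $\Psi=\si_k^{1/k}$ gives
\[
Q\geq\sum_kc_k\Big(\frac{k+1}{k}\frac{\dot\si_k^2}{\si_k}+k\si_k\Big)-\phi''.
\]
The constraints are $\sum c_k\si_k=\phi$ and $\sum c_k\dot\si_k=\phi'$. By Cauchy--Schwarz,
\[
Q\geq\frac{\ell+1}{\ell}\frac{\phi'^2}{\phi}+j\phi-\phi''
=\ell\phi^{1+1/\ell}\Big((\phi^{-1/\ell})''+\frac j\ell\phi^{-1/\ell}\Big)\geq0.\qedhere
\]
\end{proof}

\begin{cor}[Viscosity solutions]
Let $\Omega\subset\bbR^n$ be a domain. Let $F$ be smooth, uniformly elliptic and null convex on $\Sym(n)\times\bbR^n\times\bbR\times\Omega$, with $F(0,p,z,x)\neq0$. Then a convex viscosity solution of $F(D^2u,Du,u,x)=0$ is either locally uniformly convex, or smooth with Hessian of constant rank.
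\end{cor}

\begin{proof}
Let $l$ be a supporting affine function at $x$. Since $u$ is locally Lipschitz, $u-l\geq0$ satisfies Pucci's extremal inequalities with locally bounded right hand side. The Harnack inequality \cite[Thm.~4.3]{CC} gives $(u-l)(y)\leq C|y-x|^2$, locally uniformly in $x$. Hence $u\in C^{1,1}_{\rm loc}$ and the equation holds almost everywhere. By Theorem \ref{iff}, the closed set of degenerate points is open, and the claim follows.
\end{proof}

\begin{rem}\label{examples}
The following examples mark the limits of the theorems.
\begin{enumerate}[(a)]
\item The operator $\tr A-12x_1^2$ is null convex by \eqref{Qhom}, and $u=x_1^4$ is a solution. So the rank can drop to zero.
\item An operator defined only on positive definite forms is trivially null convex. Pogorelov's solutions of $\det D^2u=1$ for $n\geq3$ \cite{Pog} have unbounded Hessian and are affine on a segment along which they are not smooth. Adding $C|x|^2$ to the non-classical $C^{1,1}$ solutions of \cite{NV} shows that in the first alternative of Theorem \ref{CRT} the solution need not be smooth.
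\item For Lipschitz $F$, the values at singular forms do not decide the CRT. In $\bbR^2$ let $w=|x|(x_1^2-x_2^2)$ and $u=\frac12x_2^2+w$. Both $w_{11}$ and $-w_{22}$ lie between $|x|$ and $6|x|$, and $\la_1(D^2u)=w_{11}+O(|x|^2)$. Near $0$ the function $\kappa=\Delta w/\la_1(D^2u)$ therefore satisfies $-6\leq \kappa\leq6/7$ and $|D\kappa|\leq C/|x|$. The operator
\[
F(A,x)=\tr A-1-\kappa(x)\min\{\max(\la_1(A),0),\,7|x|\}
\]
is Lipschitz and uniformly elliptic, and it equals $\tr A-1$ at singular $A\geq0$. But $u\in C^{2,1}$ is a convex solution whose rank drops at $0$.
\end{enumerate}
\end{rem}

\section{The Null Block of a Smooth Solution}\label{sec:smooth}

We work with the restriction of $\al$ to the span of its small eigenvectors. This is a smooth tensor, and the only difficulty is that the error terms contain its full gradient. The test function in the next lemma absorbs them. It is a variant of the quotient introduced for this purpose by Bian and Guan \cite{BG09}. Norms are Hilbert--Schmidt norms.

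\begin{lemma}\label{hopf}
Let $E$ be a Euclidean vector bundle with a metric connection over a connected Riemannian manifold. Let $L=a^{ij}\n_i\n_j$ with continuous $(a^{ij})>0$. Suppose $S\geq0$ is a smooth symmetric endomorphism of $E$ with
\[
\langle (LS)v,v\rangle\leq C(|S|+|\n S|)
\]
for all unit eigenvectors $v$ of $S$. If $S$ vanishes at one point, then $S\equiv0$.
\end{lemma}

\begin{proof}
Put $\psi=2\tr S-|S|$, so that $|S|\leq\psi\leq2\tr S$. Where $S\neq0$, write $N=S/|S|$ and $\n_iS=(\n_i|S|)N+T_i$ with $T_i\perp N$. Then
\[
\n_i\psi=\frac{\psi}{|S|}\n_i|S|+2\tr T_i,\qquad
L\psi=\langle2I-N,LS\rangle-\frac{a^{ij}\langle T_i,T_j\rangle}{|S|}.
\]
The first identity gives $|\n S|\leq C(|\n\psi|+|T|)$. The endomorphism $2I-N$ lies between $I$ and $2I$ and is diagonal in an eigenbasis of $S$. Hence, with locally uniform constants,
\[
L\psi\leq C(\psi+|\n\psi|+|T|)-c\frac{|T|^2}{|S|}\leq C'(\psi+|\n\psi|)\quad\text{on }\{\psi>0\}.
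\]
If $S\not\equiv0$, some small ball in $\{\psi>0\}$ has a zero $y$ of $\psi$ on its boundary. By Hopf's lemma \cite[Lem.~3.4]{GT}, $\psi$ grows at least linearly along the inner normal at $y$. This contradicts $\psi\leq2\tr S=O(\dist(\cdot,y)^2)$.
\end{proof}

Now let $\al$ be a smooth Codazzi tensor with values in $\cU$, not necessarily a solution. Suppose $\al(x_0)\geq0$ has a kernel of dimension $m\geq1$. Near $x_0$, the eigenvectors of $\la_1,\dots,\la_m$ span a smooth bundle $E$, to which we give the induced connection. Let $P$ be the orthogonal projection onto $E^\perp$ and put
\[
S=\al|_E,\qquad\varrho=|S|+|\n S|,\qquad w=F(\al,\cdot),\qquad L=F^{ij}(\al,\cdot)\n_i\n_j.
\]
Near $x_0$, each unit eigenvector $v\in E$ determines a null triple $(A,\eta,v)$ by
\begin{equation}\label{triple}
A=P\al P,\qquad\eta=P(\n_v\al)P.
\end{equation}
Everything in the rest of this section also applies to \eqref{jet}, with $\al=r[u]$ and $w=F(r[u],du,u,\cdot)$.

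\begin{lemma}\label{identity}
Uniformly near $x_0$,
\begin{gather}
F(A,\cdot)=w+O(|S|),\qquad\dot F(A,\eta,v)=\n_vw+O(\varrho),\label{constraints}\\
\langle(LS)v,v\rangle=\n^2w(v,v)-Q(A,\eta,v)+O(\varrho).\label{main identity}
\end{gather}
\end{lemma}

\begin{proof}
Since $\al(E,E^\perp)=0$, we have $\n_iS=(\n_i\al)|_{E\times E}$. For $X\in E$ and any $Y$, the Codazzi equation gives $(\n_v\al)(X,Y)=(\n_YS)(X,v)$. Therefore
\begin{equation}\label{errors}
\al-A=O(|S|),\qquad\n_v\al-\eta=O(|\n S|).
\end{equation}
Differentiating $w$ along $\ga$ gives
\begin{equation}\label{diff}
\n_vw=\dot F(\al,\n_v\al,v),\qquad
\n^2w(v,v)=\ddot F(\al,\n_v\al,v)+F^{ij}(\n^2_{v,v}\al)_{ij}.
\end{equation}
In the case of \eqref{jet}, the pair $(du,u)$ solves \eqref{transport} with the extra term $\al(\ga',\cdot)$ in the second equation. Its first two derivatives at $t=0$ differ from those of $(p,z)$ by $O(|\al v|+|(\n_v\al)v|)=O(\varrho)$, so \eqref{diff} holds up to $O(\varrho)$. In both cases \eqref{errors} and \eqref{diff} prove \eqref{constraints}.

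Let $\al v=\la v$, and let $e_{m+1},\dots,e_n$ be an orthonormal eigenbasis of $E^\perp$. Extend $v$ to a section of $E$. Differentiating $\al(E,E^\perp)=0$ gives
\[
P\n_jv=-\sum_{r>m}\frac{(\n_j\al)(v,e_r)}{\la_r-\la}\,e_r.
\]
A second differentiation of $\n_iS=(\n_i\al)|_{E\times E}$ then yields
\[
\langle(LS)v,v\rangle=F^{ij}(\n^2_{i,j}\al)(v,v)-2\sum_{r>m}F^{ij}\frac{(\n_i\al)(v,e_r)\,(\n_j\al)(v,e_r)}{\la_r-\la}.
\]
We have $(\n_i\al)(v,e_r)=\eta_{ir}+O(\varrho)$ and $\la=O(\varrho)$, and the $\la_r$ are bounded away from zero. So the last term is $-2F^{ij}(\eta A^+\eta)_{ij}+O(\varrho)$. By the Codazzi and Ricci identities,
\[
(\n^2_{X,Y}\al)(v,v)=(\n^2_{v,v}\al)(X,Y)-\al(R_vX,Y)-\al(R(X,v)Y,v),
\]
and the final term is $O(|S|)$. Inserting \eqref{diff} and using \eqref{errors} gives \eqref{main identity}.
\end{proof}

\begin{thm}\label{along}
Let $F$ be an elliptic operator and $\al$ a smooth solution with $\al(x_0)$ singular. The rank of $\al$ is constant near $x_0$ if and only if, for some $C$, the triples \eqref{triple} satisfy
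\begin{equation}\label{along ineq}
Q(A,\eta,v)\geq-C\varrho\qquad\text{near }x_0.
\end{equation}
This inequality holds if $F$ is null convex and $\al(x_0)\neq0$.
\end{thm}

\begin{proof}
Here $w=0$, and the rank is constant near $x_0$ exactly when $S\equiv0$ near $x_0$. If $S\equiv0$, then $Q=0$ by \eqref{main identity}. Conversely, \eqref{along ineq} and \eqref{main identity} give the hypothesis of Lemma \ref{hopf}.

Suppose $F$ is null convex and $\al(x_0)\neq0$. Then $F^{ij}A_{ij}\geq c>0$ near $x_0$. By \eqref{constraints} we can choose first $s=O(|S|)$ and then $s'=O(\varrho)$ so that the null triple $((1+s)A,\eta+s'A,v)$ satisfies $F=\dot F=0$. For this triple $Q\geq0$. Since $A^+$ is bounded, $Q$ is uniformly Lipschitz in $(s,s')$, and \eqref{along ineq} follows.
\end{proof}

\begin{rem}
In the notation of \cite{BIS}, $\Phi$-inverse concavity at $A+\ep g$ gives, as $\ep\to0$, the inequality $Q(A,\eta,v)\geq\omega_F(A)(\eta,v)$. By \eqref{errors}, the right hand side is $\omega_F(\al)(\n_v\al,v)+O(\varrho)$. The hypothesis of \cite[Thm.~1.6]{BIS} bounds this from below by $-C\varrho$. Hence Theorem \ref{along} contains that result.
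\end{rem}

\section{Necessity}\label{sec:necessity}

\begin{lemma}\label{corank}
If $F$ is not null convex, there is a null triple with $\ker A=\bbR v$, $|v|=1$, $F=\dot F=0$ and $Q<0$.
\end{lemma}

\begin{proof}
Take any null triple violating Definition \ref{def:null}. Choose a unit vector $e\in\ker A$ with $v\in\bbR e$, and let $\Pi$ be the projection onto $\ker A\cap e^\perp$. For small $\ep>0$ put
\[
A_\ep=(1+s)A+\ep\Pi,\qquad\eta_\ep=\eta+s'A,\qquad v_\ep=v+\ep e\neq0.
\]
Since $F^{ij}A_{ij}>0$, we can choose $s,s'=O(\ep)$ so that $F=\dot F=0$ for the new triple. We have $\ker A_\ep=\bbR e$ and $\eta_\ep A_\ep^+\eta_\ep=(1+s)^{-1}\eta_\ep A^+\eta_\ep$. Thus $Q<0$ for small $\ep$. Finally, divide $(\eta_\ep,v_\ep)$ by $|v_\ep|$.
\end{proof}

The next lemma is a standard form of local solvability.

\begin{lemma}\label{solve}
Let $H$ and $u_0$ be smooth. Suppose $H$ is strictly elliptic at the $2$-jet of $u_0$ at $0\in\bbR^n$, and $H(D^2u_0,Du_0,u_0,x)=O(|x|^3)$. Then $H(D^2u,Du,u,x)=0$ has a smooth solution near $0$ with $u-u_0=O(|x|^5)$.
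\end{lemma}

\begin{proof}
Let $X\subset C^{4,1/2}(\bar B_1)$ consist of the functions whose $4$-jet at $0$ vanishes, and $Y\subset C^{2,1/2}(\bar B_1)$ of those whose $2$-jet at $0$ vanishes. For $u(x)=u_0(x)+\rho^2W(x/\rho)$ the equation reads $\mathcal F(\rho,W)=0$, where
\[
\mathcal F(\rho,W)(y)=H\big(D^2u_0(\rho y)+D^2W,\ Du_0(\rho y)+\rho DW,\ u_0(\rho y)+\rho^2W,\ \rho y\big).
\]
This is a $C^1$ map from a neighborhood of $(0,0)$ in $\bbR\times X$ to $Y$, and $\mathcal F(0,0)=0$. The derivative $D_W\mathcal F(0,0)$ is the constant coefficient operator $L_0=H^{ij}\del_i\del_j$. Given $f\in Y$, solve $L_0W=f$ with zero boundary values and subtract from $W$ its Taylor polynomial of degree four, which $L_0$ annihilates. This is a bounded right inverse $Y\to X$. The implicit function theorem gives a solution for small $\rho>0$, and Schauder theory shows that it is smooth near $0$.
\end{proof}

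\begin{thm}\label{counter}
Let $M$ have constant curvature and suppose $F$ in \eqref{jet} is not null convex. Then there are a point $x_0$, a number $\mu>0$ and a smooth solution $u$ near $x_0$ such that $\la_1(r[u])$ is a simple eigenvalue and
\[
\la_1(r[u])=\tfrac\mu2\dist(\cdot,x_0)^2+O(\dist(\cdot,x_0)^3).
\]
\end{thm}

\begin{proof}
Let $(A,\eta,v)$ be the triple of Lemma \ref{corank}, based at $(p,z,x_0)$. Use normal coordinates $x=(x_1,x')$ centered at $x_0$ with $\del_1=v$. Freeze $F^{ij}$ at $(A,p,z,x_0)$ and put
\[
L_0=F^{ij}\del_i\del_j,\qquad L'=\sum_{i,j>1}F^{ij}\del_i\del_j.
\]
After a linear change of $x'$, the operator $L'$ is the Laplacian. So it maps the homogeneous polynomials in $x'$ of degree $d$ onto those of degree $d-2$.

We construct a quartic polynomial $u_0$, and write $w=F(r[u_0],du_0,u_0,\cdot)$ and $\la_1=\la_1(r[u_0])$. Adding to $u_0$ a homogeneous polynomial $U$ of degree $d\geq2$ adds $D^dU$ to $\n^{d-2}r[u_0](0)$ and leaves the lower derivatives unchanged. Since $\n r[u_0]$ is totally symmetric, we can arrange
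\[
u_0=z,\qquad du_0=p,\qquad r[u_0]=A,\qquad\n_vr[u_0]=\eta\qquad\text{at }0.
\]
Then $\la_1(0)=0$ and $\del_i\la_1(0)=\eta_{1i}=0$. Thus $\varrho(0)=0$, and Lemma \ref{identity} holds at $0$ without error terms. In particular $w(0)=\del_1w(0)=0$. Adding a cubic form $U(x')$ preserves these data and adds $L'U$ to the linear part of $w$. So we can achieve $dw(0)=0$.

Adding a quartic form $U$ adds $L_0U$ to the quadratic part of $w$, and $\del_1^2U$ to that of $\la_1$. Choose $U$ so that
\[
\n^2\la_1(0)=\mu g,\qquad\mu:=-Q(A,\eta,v)\Big/\sum_iF^{ii}>0.
\]
Then \eqref{main identity} gives $\del_1^2w(0)=0$. Hence the quadratic part of $w$ has the form $b_0(x')+x_1b_1(x')$. Choose a cubic form $U_1(x')$ and a quartic form $U_0(x')$ with
\[
L'U_1=-b_1,\qquad L'U_0=-b_0-2\sum_{j>1}F^{1j}\del_jU_1.
\]
Adding $U_0+x_1U_1$ makes $w=O(|x|^3)$ and does not change $\n^2\la_1(0)$. Lemma \ref{solve} provides an exact solution $u$ of the equation with the same $4$-jet. It has the stated expansion, and in particular $r[u]\geq0$ near $x_0$.
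\end{proof}

\section{Bounded Solutions}\label{sec:weak}

The constant in \eqref{along ineq} depends on the derivatives of $\al$, so Theorem \ref{along} cannot be extended by approximation. We show instead that degenerate points are never singular. For a function $u$ on a Euclidean domain put
\[
\theta(u;y,r)=r^{-2}\min_T\sup_{B_r(y)}|u-T|,
\]
where $T$ ranges over the polynomials of degree at most two, which we call quadratic. This quantity is continuous in $(y,r)$. It tends to $0$ with $r$ if $u$ has a second order expansion at $y$, and for $u\in C^{1,1}$ this holds at almost every $y$. We use the fact that, for $C^{1,1}$ functions and uniformly elliptic operators, differential inequalities hold almost everywhere if and only if they hold in the viscosity sense \cite{Lions}.

Fix a compact convex set $\cC\subset\Sym(n)$, its closed $\delta$-neighborhood $\cC'$ and $\Lambda\geq1$. Let $\cG$ be the set of $G\in C^2(\cC')$ with $\Lambda^{-1}I\leq(G^{ij})\leq\Lambda I$ and $|D^2G|\leq\Lambda$. Each $G\in\cG$ has the uniformly elliptic extension
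\[
X\mapsto\min_{Y\in\cC'}\{G(Y)+\mathcal M^+(X-Y)\}
\]
to $\Sym(n)$, where $\mathcal M^+$ is Pucci's maximal operator with constants $\Lambda^{-1},\Lambda$. The following lemma is a version of the results in \cite{Savin,dPT}. We include its proof.

\begin{lemma}\label{flat}
There are $\ep,C>0$, depending only on $\cC,\delta,\Lambda$, with this property. Let $u\in C^{1,1}(B_1)$ with $D^2u\in\cC$ almost everywhere and $\theta(u;0,1)\leq\ep$. Suppose that for each $y\in B_{1/2}$ there is $G_y\in\cG$ with
\[
|G_y(D^2u(x))|\leq\ep^2|x-y|^{1/2}\quad\text{for almost all }x\in B_1.
\]
Then $\|D^2u\|_{C^{1/2}(B_{1/4})}\leq C$.
\end{lemma}

\begin{proof}
We claim that there are $\ep_0,\rho\in(0,1/2)$ such that, for $G\in\cG$, $D^2u\in\cC$ and $0<\si\leq\ep_0$,
\begin{equation}\label{improve}
\theta(u;0,1)\leq\si,\quad|G(D^2u)|\leq\ep_0\si\quad\Longrightarrow\quad\theta(u;0,\rho)\leq\rho^{1/2}\si.
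\end{equation}
Suppose that, for a $\rho$ to be fixed below, this fails for $u_k$, $G_k$ and $\si_k\leq\ep_k\to0$. Choose quadratic $T_k$ such that $w_k=(u_k-T_k)/\si_k$ satisfies $|w_k|\leq1$. Averaging $D^2u_k$ against a bump function shows that $A_k=D^2T_k$ has distance $O(\si_k)$ from $\cC$. The operators
\[
H_k(X)=\si_k^{-1}\big(G_k(A_k+\si_kX)-G_k(A_k)\big)
\]
are uniformly elliptic. Along a subsequence they converge locally uniformly to a linear operator $a^{ij}X_{ij}$ with $\Lambda^{-1}I\leq a\leq\Lambda I$.

With $c_k=-G_k(A_k)/\si_k$ we have $|H_k(D^2w_k)-c_k|\leq\ep_k$ in the viscosity sense. Touching $w_k$ by vertical translates of $\pm3|x|^2$ shows that $c_k$ is bounded. By the Krylov--Safonov estimate \cite[Prop.~4.10]{CC}, a subsequence of $w_k$ converges locally uniformly to a solution of $a^{ij}w_{ij}=c$ with $|w|\leq1$. Interior estimates for third derivatives give $\theta(w;0,\rho)\leq C_0(n,\Lambda)\rho$. This is a contradiction if $\rho$ was chosen with $C_0\rho<\rho^{1/2}$.

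Put $\ep=\ep_0/4$. For $y\in B_{1/2}$ we have $\theta(u;y,1/2)\leq4\ep$. Rescaling \eqref{improve} with $G=G_y$ gives by induction $\theta(u;y,\rho^j/2)\leq4\ep\rho^{j/2}$. Campanato's characterization of $C^{2,1/2}$ finishes the proof.
\end{proof}

Now let $G$ be an elliptic operator on $\bbR^n$ that does not depend on $x$. Let $\cC$ be a compact convex set of non-negative matrices in its domain. An \emph{entire solution} is a function $w\in C^{1,1}_{\rm loc}(\bbR^n)$ with $D^2w\in\cC$ and $G(D^2w)=0$ almost everywhere. We need the following compactness property.

\begin{enumerate}
\item[(C)] Let $u_k$ be $C^{1,1}$ on balls exhausting $\bbR^n$, with $u_k(0)=0$ and $Du_k(0)=0$. Suppose $\dist(D^2u_k,\cC)$ and $G(D^2u_k)$ tend to $0$ in $L^\infty_{\rm loc}$. Then a subsequence converges in $C^1_{\rm loc}$ to an entire solution.
\end{enumerate}

Indeed, the Hessian of a limit lies in $\cC$ by convexity, and the equation for the extension of $G$ passes to the limit in the viscosity sense. We write
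\[
u^{y,r}(x)=r^{-2}\big(u(y+rx)-u(y)-rDu(y)\cdot x\big).
\]

\begin{thm}[Liouville theorem]\label{liouville}
If $G$ is null convex, then every entire solution with $\essinf\la_1(D^2w)=0$ is quadratic.
\end{thm}

\begin{proof}
We use induction on $n$. For $n=1$ the function $G$ is strictly increasing on $\cC$, so $w''$ is constant. Let $n\geq2$. If $G(0)$ is defined and equals $0$, then ellipticity forces $D^2w=0$. So we may assume that $0$ is not a zero of $G$. Let $\ep$ be given by Lemma \ref{flat}. Call $y$ \emph{regular} if $w$ is smooth near $y$. By that lemma and Schauder theory, $y$ is regular as soon as $\theta(w;y,r)\leq\ep$ for one $r>0$.

\emph{Step 1: an entire solution that is affine on a ray is quadratic.}
After a rigid motion and subtraction of a tangent plane, $w\geq0$ and $w(te_n)=0$ for $t\geq0$. By convexity $w$ is then non-increasing in $x_n$. The function $w(x)-w(x+e_n)\geq0$ vanishes at $0$, and it solves a linear uniformly elliptic equation because $\cC$ is convex. By the strong maximum principle \cite[Thm.~9.6]{GT} it vanishes identically. Hence $w=\bar w(x_1,\dots,x_{n-1})$, and $\bar w$ is an entire solution for $\bar G(X)=G(X\oplus0)$.

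The domain of $\bar G$ is an open convex cone containing a non-negative matrix $X_0$. It contains every $X>0$, because $tX\geq X_0$ for large $t$. Null convexity of $G$ gives
\begin{equation}\label{face}
\bar G^{ij,kl}\eta_{ij}\eta_{kl}+2\bar G^{ij}(\eta X^+\eta)_{ij}\geq0
\end{equation}
whenever $X\geq0$, $\bar G(X)=0$, $\ker X\subset\ker\eta$ and $\bar G^{ij}\eta_{ij}=0$. In particular $\bar G$ is null convex. If $\essinf\la_1(D^2\bar w)=0$, the induction hypothesis applies.

Otherwise $bI\leq D^2\bar w\leq b^{-1}I$ for some $b>0$. Put $\Theta(B)=\bar G(B^{-1})$ for $B>0$. This function has negative definite derivative. By \eqref{face} for $X>0$, its Hessian is non-negative on the tangent spaces of $\{\Theta=0\}$. So the closed set
\[
\mathcal K=\{B\geq bI\colon\Theta(B)\leq0\}
\]
is locally convex. It is connected, since it contains the segments from any two of its points to their sum. A closed, connected, locally convex set is convex by the Tietze--Nakajima theorem \cite{Val}. Let $\Sigma=\{\Theta=0\}\cap\{bI\leq B\leq b^{-1}I\}$ and
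\[
H(B)=\min_{B_0\in\Sigma}D\Theta(B_0)(B_0-B).
\]
Then $H$ is concave and uniformly elliptic, and $H=0$ on $\Sigma$ by the convexity of $\mathcal K$. Since $D\bar w$ is bi-Lipschitz, the Legendre transform $w^*$ of $\bar w$ is $C^{1,1}$ with $D^2w^*\in\Sigma$ almost everywhere. Hence $H(D^2w^*)=0$ in the viscosity sense. The Evans--Krylov theorem \cite[Thm.~6.6]{CC} gives $[D^2w^*]_{C^\kappa(B_R)}\leq CR^{-\kappa}$ for some $\kappa>0$ and all $R\geq1$. So $w^*$ and $\bar w$ are quadratic.

\emph{Step 2: an entire solution with singular Hessian at a regular point $y_0$ is quadratic.}
The set $Z=\{Dw=Dw(y_0)\}$ is closed and convex, and $w$ is affine on it. Let $y\in Z$ be a regular point with singular Hessian. By Theorem \ref{along}, the map $Dw$ has constant rank less than $n$ near $y$. So near $y$ the set $Z$ is a submanifold without boundary of positive dimension. Hence $\dim Z\geq1$, and $y$ lies in the relative interior of $Z$.

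Now let $y\in Z$ be arbitrary. It is an endpoint of a segment in $Z$. By (C), $w^{y,r}$ converges along a sequence $r\to0$ to an entire solution that vanishes on a ray. This limit is quadratic by Step 1. Hence $\theta(w;y,r)\to0$ along the sequence, and $y$ is regular. The Hessian at $y$ vanishes in the direction of the segment. So $Z$ is both open and closed in its affine hull. It therefore contains a line, and Step 1 applies to $w$.

\emph{Step 3: the general case.}
Suppose $w$ is not quadratic. Choose points $y_k$ of twice differentiability with $\la_1(D^2w(y_k))\to0$. If $\theta(w;y_k,r)\leq\ep$ for all $r$, then Lemma \ref{flat} would give $[D^2w]_{C^{1/2}(B_{r/4}(y_k))}\leq Cr^{-1/2}$ for all $r$, and $w$ would be quadratic. Hence there are $r_k>0$ with $\theta(w;y_k,r_k)=\ep$. By (C) and Lemma \ref{flat}, a subsequence of $w^{y_k,r_k}$ converges to an entire solution $w_\infty$, and the convergence is $C^2$ near $0$. Then $0$ is a regular point of $w_\infty$ with singular Hessian, while $\theta(w_\infty;0,1)=\ep$. This contradicts Step 2.
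\end{proof}

\begin{proof}[Proof of Theorem \ref{CRT}]
Let $x_0$ be degenerate. We use coordinates centered at $x_0$ with $g_{ij}(0)=\delta_{ij}$, and now write components in these coordinates.

\emph{A potential.} The Codazzi equation reads $\del_i\al_{jk}-\del_j\al_{ik}=f_{ijk}$, where $f$ is linear in $\al$ with smooth coefficients. On a coordinate ball solve $\Delta u=\sum_i\al_{ii}$ with the Euclidean Laplacian, and put $\be=\al-D^2u$. In the sense of distributions,
\begin{equation}\label{beta}
\Delta\be_{jk}=\sum_i(\del_if_{ijk}+\del_jf_{iki}).
\end{equation}
Since $f$ is bounded, $\be\in W^{1,q}_{\rm loc}$ for all $q<\infty$. Thus $\be\in C^{1/2}_{\rm loc}$ and $u\in C^{1,1}_{\rm loc}$. By adding a quadratic polynomial to $u$ we arrange $\be(0)=0$.

\emph{The frozen operators.} Near $0$, the tensor $\al$ takes values in a compact set of non-negative forms in $\cU$. Let $\cC_0\subset\cU_{x_0}$ be the convex hull of the fibre of this set over $x_0$. Then the essential supremum of $\dist(D^2u,\cC_0)$ over $B_r$ tends to $0$ with $r$. Let $\cC$ be a small closed neighborhood of $\cC_0$. For suitable $\delta,\Lambda$ and all $y$ near $0$, the functions $G_y(X)=F(X+\be(y),y)$ belong to $\cG$, and
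\begin{equation}\label{frozen}
|G_y(D^2u(x))|\leq C|x-y|^{1/2}\quad\text{for almost all $x$ near }0.
\end{equation}
The operator $G_0=F(\cdot,x_0)$ is null convex on $\bbR^n$, by Definition \ref{def:null} with $v=0$. Let $\ep$ be given by Lemma \ref{flat}. Rescaling by $r$ multiplies the constant in \eqref{frozen} by $r^{1/2}$. So the lemma applies to $u^{y,r}$ whenever $y$ and $r$ are small and $\theta(u;y,r)\leq\ep$.

\emph{Flatness at a small scale.} Suppose $\theta(u;0,r)>\ep$ for all small $r$. Since $0$ is degenerate and $\theta$ is continuous, there are points $y_k\to0$ of twice differentiability with
\[
\la_1(D^2u(y_k))\to0,\qquad\theta(u;y_k,1/k)>\ep.
\]
Choose $r_k<1/k$ with $\theta(u;y_k,r_k)=\ep$. By \eqref{frozen}, (C) and Lemma \ref{flat}, a subsequence of $u^{y_k,r_k}$ converges to an entire solution $w$ for $G_0$ and $\cC_0$, in $C^2$ near $0$. Then $D^2w(0)$ is singular and $\theta(w;0,1)=\ep$, which contradicts Theorem \ref{liouville}. Hence $\theta(u;0,r)\leq\ep$ for arbitrarily small $r$, and Lemma \ref{flat} shows that $\al\in C^{1/2}$ near $0$.

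\emph{Conclusion.} If $\al\in C^{k,1/2}$ near $0$, then $\be\in C^{k+1,1/2}$ by \eqref{beta}. Schauder estimates for the difference quotients of $F(D^2u+\be,x)=0$ then give $\al\in C^{k+1,1/2}$. So $\al$ is smooth near $x_0$, and $\al(x_0)$ is singular. If $\al(x_0)\neq0$, the rank is constant near $x_0$ by Theorem \ref{along}.

Under the assumptions of the last statement, $\al(x_0)=0$ is impossible. The closed set of degenerate points is then open, so it is empty or all of $M$. These are the two alternatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
Assume (i) and let $u$ be a $C^{1,1}$ solution. In coordinates, $r[u]=D^2u+\be$ with $\be$ Lipschitz, and the operator $(A,x)\mapsto F(A,du(x),u(x),x)$ is smooth in $A$ and Lipschitz in $x$. The second and third parts of the preceding proof use no more than this. They show that $u\in C^{2,1/2}$ near each degenerate point. Schauder theory makes $u$ smooth there, and Theorem \ref{along} gives (iii). Clearly (iii) implies (ii). Finally, Theorem \ref{counter} shows that (ii) implies (i), and it proves the last assertion.
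\end{proof}

\begin{thebibliography}{LXZ26b}

\bibitem[ALL97]{ALL} O. Alvarez, J.-M. Lasry, and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. \textbf{76} (1997), 265--288.

\bibitem[AMZ13]{AMZ} B. Andrews, J. McCoy, and Y. Zheng, \emph{Contracting convex hypersurfaces by curvature}, Calc. Var. Partial Differential Equations \textbf{47} (2013), 611--665.

\bibitem[BG09]{BG09} B. Bian and P. Guan, \emph{A microscopic convexity principle for nonlinear partial differential equations}, Invent. Math. \textbf{177} (2009), 307--335.

\bibitem[BG10]{BG10} B. Bian and P. Guan, \emph{A structural condition for microscopic convexity principle}, Discrete Contin. Dyn. Syst. \textbf{28} (2010), 789--807.

\bibitem[BIS23]{BIS} P. Bryan, M. N. Ivaki, and J. Scheuer, \emph{Constant rank theorems for curvature problems via a viscosity approach}, Calc. Var. Partial Differential Equations \textbf{62} (2023); arXiv:2012.03867.

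\bibitem[CC95]{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

\bibitem[CF85]{CF} L. Caffarelli and A. Friedman, \emph{Convexity of solutions of semilinear elliptic equations}, Duke Math. J. \textbf{52} (1985), 431--456.

\bibitem[CGM07]{CGM} L. Caffarelli, P. Guan, and X.-N. Ma, \emph{A constant rank theorem for solutions of fully nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{60} (2007), 1769--1791.

\bibitem[CY10]{CY} S.-Y. A. Chang and Y. Yuan, \emph{A Liouville problem for the sigma-2 equation}, Discrete Contin. Dyn. Syst. \textbf{28} (2010), 659--664.

\bibitem[DS83]{DS} A. Derdzi\'nski and C.-L. Shen, \emph{Codazzi tensor fields, curvature and Pontryagin forms}, Proc. London Math. Soc. \textbf{47} (1983), 15--26.

\bibitem[dPT16]{dPT} D. dos Prazeres and E. Teixeira, \emph{Asymptotics and regularity of flat solutions to fully nonlinear elliptic problems}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{15} (2016), 485--500.

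\bibitem[GT01]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[GM03]{GM} P. Guan and X.-N. Ma, \emph{The Christoffel--Minkowski problem I: Convexity of solutions of a Hessian equation}, Invent. Math. \textbf{151} (2003), 553--577.

\bibitem[HMS04]{HMS} C. Hu, X.-N. Ma, and C. Shen, \emph{On the Christoffel--Minkowski problem of Firey's $p$-sum}, Calc. Var. Partial Differential Equations \textbf{21} (2004), 137--155.

\bibitem[JT04]{JT} S. Janson and J. Tysk, \emph{Preservation of convexity of solutions to parabolic equations}, J. Differential Equations \textbf{206} (2004), 182--226.

\bibitem[KL87]{KL} N. Korevaar and J. Lewis, \emph{Convex solutions of certain elliptic equations have constant rank Hessians}, Arch. Rational Mech. Anal. \textbf{97} (1987), 19--32.

\bibitem[Lio83]{Lions} P.-L. Lions, \emph{A remark on Bony maximum principle}, Proc. Amer. Math. Soc. \textbf{88} (1983), 503--508.

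\bibitem[LM06]{LM} P.-L. Lions and M. Musiela, \emph{Convexity of solutions of parabolic equations}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006), 915--921.

\bibitem[LXZ26a]{LXZ1} T. Liu, L. Xu, and Y. Zhou, \emph{A hyperbolic microscopic convexity principle}, arXiv:2611.35751.

\bibitem[LXZ26b]{LXZ2} T. Liu, L. Xu, and Y. Zhou, \emph{Sharp local minimum constant rank theorems for elementary Hessian symmetric functions}, arXiv:2612.34642.

\bibitem[NV07]{NV} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. \textbf{17} (2007), 1283--1296.

\bibitem[OY24]{OY} W. J. Ogden and Y. Yuan, \emph{A constant rank theorem for special Lagrangian equations}, arXiv:2405.18603.

\bibitem[Pog78]{Pog} A. V. Pogorelov, \emph{The Minkowski multidimensional problem}, Winston, 1978.

\bibitem[Sav07]{Savin} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

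\bibitem[SW16]{SW16} G. Sz\'ekelyhidi and B. Weinkove, \emph{On a constant rank theorem for nonlinear elliptic PDEs}, Discrete Contin. Dyn. Syst. \textbf{36} (2016), 6523--6532.

\bibitem[SW21]{SW21} G. Sz\'ekelyhidi and B. Weinkove, \emph{Weak Harnack inequalities for eigenvalues and constant rank theorems}, Comm. Partial Differential Equations \textbf{46} (2021), 1585--1600.

\bibitem[Val64]{Val} F. A. Valentine, \emph{Convex sets}, McGraw-Hill, 1964.

\bibitem[ZZ26]{ZZ} X. Zhou and R. Zhu, \emph{Rigidity for convex entire solutions to the $k$-Hessian equation}, arXiv:2609.20445.

\end{thebibliography}

\end{document}
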